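\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry,booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}_0}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\YD}{\mathcal{YD}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sss}{\mathrm{ss}}

\title[Generation over arbitrary finite groups]{Generation of pointed Hopf algebras over arbitrary finite groups in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

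\begin{document}

\begin{abstract}
Let $H$ be a finite-dimensional pointed Hopf algebra over an algebraically closed field, with group of group-like elements $G$, and suppose that $\dim H/|G|$ is prime to the characteristic. We prove that the group-like and skew-primitive elements generate a subalgebra whose index is a power of two. They generate $H$ if $G$ has no nontrivial normal $2$-subgroup. They also do so, for every $G$, if the infinitesimal braiding has no isolated composition factor of dimension greater than one. No characteristic is excluded, and the characteristic may divide $|G|$. The cases left open reduce to extensions of the Nichols algebra of a simple module by one odd central element.
\end{abstract}

\maketitle

\section{Introduction}

The Andruskiewitsch--Schneider conjecture predicts that, in characteristic zero, group-like and skew-primitive elements suffice to generate a finite-dimensional pointed Hopf algebra \cite[Conjecture~5.7]{AS}. It is a theorem of Angiono for abelian groups \cite{An}, and of Andruskiewitsch, Heckenberger and Vendramin in odd dimension \cite{AHV}. Several families over nonabelian groups are treated in \cite{ASa,ALS,AGu}. Xiong has recently proposed a proof of the whole conjecture \cite{X2}, which we do not use.

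Our subject is the same question in positive characteristic. Throughout, $\kk$ is algebraically closed of characteristic $p$. The proofs allow $p=0$, but we claim no novelty there.

Let $H$ be finite-dimensional and pointed, with $G=G(H)$, and write $\gr H\simeq Q\#\kk G$. The graded dual $R=Q^*$ is a pre-Nichols algebra of dimension $\dim H/|G|$. If $R$ is a Nichols algebra, then $H$ is generated by group-like and skew-primitive elements. This can fail when $p$ divides $\dim R$, as the algebras $\kk[x]/(x^{Np})$ show.

Xiong \cite{X1} asked whether $p\nmid\dim R$ is enough. He proved that it is, outside a finite set of primes, in three situations: for abelian $G$ and bounded $\dim R(1)$, for $G$ of odd order, and for certain sums of lines and simple modules of dimension greater than four \cite[Theorems~1.1, 1.2 and~5.4]{X1}. The excluded primes are the divisors of $|G|$ and the primes arising from torsion in Hochschild cohomology.

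We treat all finite groups and all characteristics together. The statement needs some notation. For $V\in{}^{\kk G}_{\kk G}\YD$ put $K=\langle\supp V\rangle$, and let $V_1,\dots,V_\theta$ be the composition factors of $V$ in ${}^{\kk K}_{\kk K}\YD$. The \emph{graph} of $V$ has these factors as vertices. Two of them are adjacent if the monodromy $c^2$ is not the identity on $V_i\otimes V_j$. For a simple module $U$, let $q_U$ be the scalar by which $x\in\supp U$ acts on $U_x$.

We call a factor $U$ \emph{exceptional} if it is an isolated vertex, $\dim U>1$, and the group $L=\langle\supp U\rangle$ satisfies both of the following:
\begin{enumerate}
\item[(E1)] the image of $Z(L)$ in $L/[L,L]$ has even order;
\item[(E2)] the root of unity $q_U^{\mu}$ has even order, where $\mu=[L:Z(L)[L,L]]$.
\end{enumerate}

\begin{theorem}\label{thm:main}
Let $G$ be any finite group and $R$ a finite-dimensional pre-Nichols algebra of $V\in{}^{\kk G}_{\kk G}\YD$ with $(\dim R)1_\kk\ne0$. Then $\dim R/\dim\B(V)$ is a power of two. If $V$ has no exceptional factor, then $R=\B(V)$.
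\end{theorem}

Write $O_2(G)$ for the largest normal $2$-subgroup of $G$. Passing to duals gives the following.

\begin{theorem}\label{thm:pointed}
Let $H$ be a finite-dimensional pointed Hopf algebra with group $G$ and infinitesimal braiding $V$. Suppose that $\dim H/|G|$ is nonzero in $\kk$. Let $H'$ be the subalgebra generated by the group-like and skew-primitive elements. Then $\dim H/\dim H'$ is a power of two. Moreover,
\[
H'=H,\qquad \gr H\simeq\B(V)\#\kk G
\]
whenever $V$ has no exceptional factor. This holds in each of the following cases:
\begin{enumerate}
\item $O_2(G)=1$;
\item $G$ is nilpotent, quasisimple, dihedral or symmetric;
\item $G$ is arbitrary and every isolated vertex of $V$ is one-dimensional. This includes every $V$ whose graph is connected with at least two vertices.
\end{enumerate}
\end{theorem}

In particular, no primes need be excluded in \cite[Theorem~1.1]{X1} or in the generation assertion of \cite[Theorem~1.2]{X1}. The hypothesis that $|G|$ is odd is weakened to $O_2(G)=1$.

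One would like $R=\B(V)$ to hold for every $V$. We have not proved this, and we know no counterexample. Proposition~\ref{prop:remaining} identifies the only way in which it can fail. We do not address the assertion on cocycle deformations in \cite[Theorem~1.2]{X1}.

The proof avoids presentations of Nichols algebras, and this is why no primes are lost. Following \cite{AS2,An}, we adjoin a relation that survives in $R$ as a new primitive generator. We use the twist identity and the change of characteristic from \cite{X1}, where a condition like (E1) already occurs. We then reflect $R$ itself, as in the theory of Nichols systems of Heckenberger and Schneider \cite{HSbook}.

Reflections leave only two kinds of relations to examine: those of one simple module, and those of Serre type between two simple modules. Adjoining such a relation gives a module with two or three simple summands. Over a nonabelian group, the classifications of Heckenberger and Vendramin \cite{HV1,HV2} apply to it in every characteristic. The only relations that we cannot exclude are lines with self-braiding $-1$ and trivial monodromy. Each contributes a factor two to the dimension.

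Section~\ref{sec:prim} collects facts on primitive elements and monodromy, and Section~\ref{sec:class} states the classification results. Section~\ref{sec:rel} examines the two kinds of relations. Section~\ref{sec:refl} introduces reflections and proves Theorem~\ref{thm:main}. Section~\ref{sec:pointed} turns to pointed Hopf algebras.

\section{Primitive elements and monodromy}\label{sec:prim}

All groups are finite. A \emph{module over $G$} is a finite-dimensional object of ${}^{\kk G}_{\kk G}\YD$. The braiding is $c(v\otimes w)=x\cdot w\otimes v$ for $v$ of degree $x$. A \emph{line} is a module of dimension one. For $L\le G$, a \emph{submodule over $L$} is an $L$-stable graded subspace with support in $L$. We write $W^\sss$ for the direct sum of the composition factors of $W$.

We shall use Clifford's theorem in the following form. A simple module over $G$ is semisimple over every normal subgroup containing its support, and its simple summands there have equal dimension.

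Call $W$ \emph{admissible} if $\dim\B(W)$ is finite and nonzero in $\kk$. If $R$ is a pre-Nichols algebra and $U\subseteq R(1)$, then $R_U$ denotes the subalgebra generated by $U$. The Hilbert series of an $\N^\theta$-graded algebra $R$ is $h_R$, and $\alpha_1,\dots,\alpha_\theta$ is the standard basis of $\Z^\theta$.

The first lemma extends \cite[Lemma~2.1]{X1}.

\begin{lemma}\label{lem:div}
Let $R$ be a finite-dimensional connected graded braided Hopf algebra over $G$. Let $W\subseteq\Pp(R)$ be a submodule over $L\le G$ with $r$ composition factors, and let $S$ be the subalgebra generated by $W$.
\begin{enumerate}
\item $\dim S$ divides $\dim R$.
\item There is an $\N^r$-graded pre-Nichols algebra of $W^\sss$ of dimension $\dim S$.
\item If $R$ is $\N^\theta$-graded and $B$ is a graded Hopf quotient, then $h_R/h_B$ is a polynomial with nonnegative integer coefficients. In particular, $\dim B$ divides $\dim R$.
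\end{enumerate}
Consequently, if $(\dim R)1_\kk\ne0$, every direct summand of $W^\sss$ is admissible.
\end{lemma}

\begin{proof}
By the Nichols--Zoeller theorem \cite{NZ}, $R\#\kk G$ is free over $S\#\kk L$, and hence over $S$. Its direct summand $R$ is therefore projective over the local algebra $S$, so it is free. This proves (1). The same argument shows that $R^*$ is projective over the connected graded subalgebra $B^*$. It is then graded free, which proves (3).

For (2), choose a composition series $0=W_0\subset\dots\subset W_r=W$. Order $\N^r$ by total degree, breaking ties lexicographically so that $\alpha_1<\dots<\alpha_r$. Let $F_\beta S$ be spanned by the products $W_{j_1}\cdots W_{j_n}$ with $\alpha_{j_1}+\dots+\alpha_{j_n}\le\beta$. Since the $W_j$ are submodules of primitive elements, this is a Hopf filtration. We have $F_{\alpha_j}S=\kk\oplus W_j$. Thus the associated graded Hopf algebra is generated by its part of degree one, which is $W^\sss$.

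The last assertion follows from (2), (3) and two applications of (1).
\end{proof}

A line with $q=1$ has a Nichols algebra of dimension $p$ if $p>0$, and of infinite dimension if $p=0$. A homogeneous vector of a simple module $U$ spans a line with self-braiding $q_U$ over a cyclic subgroup. Hence
\begin{equation}\label{eq:q}
U\text{ simple and admissible}\quad\Longrightarrow\quad q_U\ne1.
\end{equation}

The twist $\Theta$ acts on a vector of degree $x$ as $x$ does. On a tensor product it equals $c^2(\Theta\otimes\Theta)$. By \cite[Lemma~2.3]{X1}, the composite of $\Theta^{-1}$ with the square of the antipode is an algebra endomorphism of a graded braided Hopf algebra. Let $R$ be an $\N^\theta$-graded pre-Nichols algebra of a sum of simple modules $V_1,\dots,V_\theta$. Evaluating this endomorphism on generators and on primitive elements gives
\begin{equation}\label{eq:twist}
q_E=\prod_iq_{V_i}^{\,n_i}
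\end{equation}
for every composition factor $E$ of $\Pp(R)$ in degree $\sum n_i\alpha_i$.

If $R\ne\B(V)$, the \emph{first kernel} of $R$ is the nonzero homogeneous component of least degree in the kernel of $R\to\B(V)$. It consists of primitive elements, because the projection is injective in lower degrees.

\begin{lemma}\label{lem:mono}
Let $V$ be semisimple over $K=\langle\supp V\rangle$.
\begin{enumerate}
\item Suppose $V=V'\oplus V''$, with trivial monodromy between the summands. Then every simple summand of $V'$ is simple over $\langle\supp V'\rangle$, and $\supp V''$ acts on it by scalars.
\item Let $E$ be an admissible composition factor of $V^{\otimes n}$ having trivial monodromy with $V$. Then $E$ is a line and $q_E=-1\ne1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $v\in X_x$ and $w\in Y_y$ we have
\[
c^2(v\otimes w)=(xyx^{-1})\cdot v\otimes x\cdot w.
\]
If the monodromy is trivial, then $x$ and $y$ commute, $y$ acts on $X_x$ by a scalar, and $x$ acts on $Y_y$ by a scalar.

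In (1), it follows that $\supp V''$ preserves every graded subspace of $V'$. This gives simplicity, and Schur's lemma gives the scalars.

In (2), every homogeneous line of $E$ is stable under $\supp V$, so $\dim E=1$. The line $E$ has trivial monodromy with $V^{\otimes n}$, and hence with itself. Thus $q_E^2=1$, and \eqref{eq:q} applies.
\end{proof}

The next lemma is all that we need about diagonal braidings.

\begin{lemma}\label{lem:diag}
Let $\kk x\oplus\kk y\oplus\kk z$ be a sum of lines over an abelian group, and put $q=q_{xx}$. Suppose that
\[
1\le m<\ord q,\qquad q^{m-1}q_{xy}q_{yx}=1,\qquad
\kk z\simeq(\kk x)^{\otimes m}\otimes\kk y.
\]
Then this module is not admissible.
\end{lemma}

\begin{proof}
Suppose it is admissible, so that $q_{zz}\ne1$. The braiding matrix consists of roots of unity of $\kk$, and it can be realized over an abelian group of order prime to $p$. By \cite[Proposition~4.3]{X1}, lifting these roots of unity to $\mathbb C$ gives a finite-dimensional complex Nichols algebra. We may therefore assume $p=0$.

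The element $(\ad x)^m(y)$ is a quantum Serre relation of $\B(\kk x\oplus\kk y)$, and $q^m\ne1$. It is a minimal relation, since there are no relations in smaller multidegrees. Adjoining a line of the weight of such a relation gives an infinite-dimensional Nichols algebra. This is the content of the proof of \cite[Proposition~4.1]{An}, and it is a case of \cite[Proposition~4.5]{X1}. We have a contradiction.
\end{proof}

\begin{proposition}\label{prop:comp}
Let $V$ be semisimple over $\langle\supp V\rangle$, and let $V^{(1)},\dots,V^{(s)}$ be the sums of the vertices in the connected components of its graph. Let $R$ be a finite-dimensional pre-Nichols algebra of $V$ with $(\dim R)1_\kk\ne0$. If $R\ne\B(V)$, then the first kernel of $R$ is the sum of the first kernels of some of the algebras $R_{V^{(a)}}$.
\end{proposition}

\begin{proof}
Let $U$ and $U'$ be nonadjacent vertices, and take nonzero $u\in U_x$ and $u'\in U'_y$. The element $z=uu'-(x\cdot u')u$ is primitive. The group $\langle x,y\rangle$ is abelian and acts on $u$ and on $u'$ by scalars. If $z\ne0$, then $\kk u\oplus\kk u'\oplus\kk z$ is admissible by Lemma~\ref{lem:div}. This contradicts Lemma~\ref{lem:diag} with $m=1$. So $z=0$.

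It follows that the first of the maps
\[
R_{V^{(1)}}\otimes\dots\otimes R_{V^{(s)}}\longrightarrow R\longrightarrow\B(V)
\simeq\B(V^{(1)})\otimes\dots\otimes\B(V^{(s)})
\]
is surjective. The isomorphism on the right is \cite[Theorem~2.2]{Gr}. Let $n$ be the degree of the first kernel. Each $R_{V^{(a)}}\to\B(V^{(a)})$ is injective below degree $n$. Hence the kernel of the composite in degree $n$ is the sum of the kernels of these maps in degree $n$.
\end{proof}

\section{Modules over nonabelian groups}\label{sec:class}

For simple modules $X$ and $Y$, let $-a_{XY}$ be the largest $m$ such that $(\ad X)^m(Y)\ne0$ in $\B(X\oplus Y)$.

The next statement is obtained from \cite[Theorem~2.1 and Section~1]{HV1} by discarding the examples whose dimension is divisible by the characteristic. The Cartan entries can be read off from the Hilbert series given there.

\begin{theorem}[Heckenberger--Vendramin]\label{thm:two}
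Let $X$ and $Y$ be simple modules over a nonabelian group $K$ generated by their supports, with $\dim X\ge\dim Y$. Suppose that their monodromy is nontrivial and that $X\oplus Y$ is admissible. Then $p\ne2$, and the pair has one of the following types.
\begin{center}
\begin{tabular}{ccc}
\toprule
type & $(\dim X,\dim Y)$ & $(-a_{XY},-a_{YX})$\\
\midrule
$\Gamma_2$ & $(2,2)$ & $(1,1)$\\
$\Gamma_3$ & $(3,2)$ or $(3,1)$ & $(2,1)$\\
$\Gamma_4$ & $(4,2)$ & $(2,1)$\\
$T$ & $(4,1)$ & $(3,1)$\\
\bottomrule
\end{tabular}
\end{center}
Each module of dimension greater than one has $q=-1$. If $\dim Y=1$, then $q_Y$ has order six and the monodromy is $q_Y^{-1}\id$. Furthermore:
\begin{enumerate}
\item In type $\Gamma_2$, we have $K=\langle g,h\rangle$ and $hg=\epsilon gh$, with $\epsilon$ central of order two. The modules $X$ and $Y$ are induced from characters $\rho$ and $\sigma$ of the centralizers of $g$ and $h$, and $\rho(\epsilon h^2)\sigma(\epsilon g^2)=1$.
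\item In type $\Gamma_3$, we have $p\ne3$, $K/Z(K)\simeq S_3$ and $\supp X=\langle\epsilon\rangle g$. Here $\epsilon$ has order three, $g$ inverts $\epsilon$, $g^2$ is central, and $\supp Y$ centralizes $\epsilon$. There is a homogeneous basis $(u_x)$ of $X$ with $c(u_x\otimes u_y)=-u_{xyx^{-1}}\otimes u_x$.
\item In type $\Gamma_4$, we have $\supp X=\langle\epsilon\rangle g$ and $\supp Y=\{h,\epsilon^{-1}h\}$. Here $\epsilon$ has order four, $g$ inverts $\epsilon$, $h$ centralizes $\epsilon$, and $ghg^{-1}=\epsilon^{-1}h$.
\end{enumerate}
\end{theorem}

We record a consequence for types $\Gamma_3$ and $\Gamma_4$:
\begin{equation}\label{eq:parity}
\parbox{0.82\textwidth}{a product of elements of $\supp X\cup\supp Y$ centralizes $\epsilon\in\langle\supp X\rangle$ if and only if it has an even number of factors from $\supp X$.}
\end{equation}

The following is read off from the classification theorem of \cite{HV2} and its list of skeletons of finite type. It holds in every characteristic.

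\begin{theorem}[Heckenberger--Vendramin]\label{thm:three}
Let $V$ be a sum of $\theta\ge3$ simple modules over the nonabelian group $\langle\supp V\rangle$. Suppose that the graph is connected and that $\dim\B(V)<\infty$. Then every vertex has dimension at most three.

If $\theta=3$, the graph is a path, and the dimensions along it are
\[
(2,2,2),\quad(2,2,1),\quad(1,1,3)\quad\text{or}\quad(1,2,3).
\]
In the last case, the line satisfies $q^2-q+1=0$.
\end{theorem}

\section{Relations in ranks one and two}\label{sec:rel}

In this section, $R$ is a finite-dimensional pre-Nichols algebra of $V$ with $(\dim R)1_\kk\ne0$, and $V$ is semisimple over $K=\langle\supp V\rangle$.

\subsection{Relations of a simple module}

\begin{proposition}\label{prop:simple}
Suppose that $V=U$ is simple and $R\ne\B(U)$. Let $E$ be a composition factor of the first kernel, and let $n$ be its degree. Then $\dim U>1$, the module $E$ is a line having trivial monodromy with $U$, and
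\[
q_E=q_U^n=-1\ne1.
\]
\end{proposition}

\begin{proof}
The module $U\oplus E$ is admissible by Lemma~\ref{lem:div}. By \eqref{eq:q} and \eqref{eq:twist}, we have $q_U\ne1$ and $q_E=q_U^n\ne1$. If $U$ were a line, then $n$ would be the order of $q_U$, which is impossible. So $\dim U>1$ and $K$ is nonabelian.

Suppose the monodromy between $U$ and $E$ is nontrivial, so that Theorem~\ref{thm:two} applies. A conjugacy class with at most two elements generates an abelian group. Therefore $\dim U\ge3$, and $(X,Y)=(U,E)$. Now $q_U=-1$, so $n$ is odd and $q_E=-1$. This excludes the pairs with $\dim Y=1$.

In the remaining types $\Gamma_3$ and $\Gamma_4$, an element of $\supp E$ centralizes $\epsilon$ and is a product of $n$ elements of $\supp U$. This contradicts \eqref{eq:parity}. Hence the monodromy is trivial, and Lemma~\ref{lem:mono}(2) finishes the proof.
\end{proof}

The odd lines disappear as soon as $U$ has a neighbour.

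\begin{lemma}\label{lem:neighbour}
Let $U$ be a vertex of $V$ which is not isolated and which is simple over $\langle\supp U\rangle$. Then $R_U=\B(U)$.
\end{lemma}

\begin{proof}
Suppose not. By Proposition~\ref{prop:simple}, $\dim U>1$, and the first kernel of $R_U$ has a composition factor $E$ over $\langle\supp U\rangle$ which is a line. If $n$ is its degree, then $q_U^n=-1$.

Choose a vertex $U'$ adjacent to $U$. Restrict to the normal subgroup generated by the supports of $U$ and $U'$, and replace $U'$ by a simple summand that still has nontrivial monodromy with $U$. Repeat this until the group stops decreasing. We obtain a pair $(X,Y)=(U,U')$ as in Theorem~\ref{thm:two}, over some subgroup $L$, with $\dim U\ge3$. In particular $q_U=-1$, so $n$ is odd.

The group degree of $E$ is central in $\langle\supp U\rangle$ and is a product of $n$ elements of $\supp U$. By \eqref{eq:parity}, the type is not $\Gamma_3$ or $\Gamma_4$. So it is $T$.

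Then $U'$ is a line whose degree acts on $U$ by a scalar, so $E$ is also a composition factor over $L$. Its monodromy with $U'$ is $q_{U'}^{-n}$. This differs from $1$, because $n$ is odd and $q_{U'}$ has order six. Thus $U\oplus U'\oplus E$ has a connected graph and a vertex of dimension four. It is admissible by Lemma~\ref{lem:div}, contrary to Theorem~\ref{thm:three}.
\end{proof}

\subsection{Relations of Serre type}

\begin{proposition}\label{prop:serre}
Let $V=U\oplus U'$ have two adjacent vertices. Suppose that $R$ is $\N^2$-graded and $R_U=\B(U)$. Then $R\to\B(V)$ is injective on $M_m=(\ad U)^m(U')$ for every $m$.
\end{proposition}

\begin{proof}
Suppose not, and take the least $m\ge1$ for which there is a nonzero kernel $Z\subseteq M_m$. Then $m\le1-a_{UU'}$.

The part of $R$ of degree one in $U'$ is $\bigoplus_bM_b\otimes\B(U)$, and likewise for $\B(V)$. Hence the projection is injective in all degrees $a\alpha_1$, and in the degrees $a\alpha_1+\alpha_2$ with $a<m$. It follows that $Z$ is primitive.

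Let $E$ be a composition factor of $Z$. The adjoint action maps $\B(U)(m)\otimes U'$ onto $M_m$. We therefore have three facts:
\begin{itemize}
\item $W=U\oplus U'\oplus E$ is admissible;
\item $E$ is a composition factor of $\B(U)(m)\otimes U'$;
\item $q_E=q_U^mq_{U'}\ne1$.
\end{itemize}

Suppose first that $K$ is abelian, with $U=\kk x$ and $U'=\kk y$, and put $q=q_{xx}$. Since $\B(U)(m)\ne0$, we have $m<\ord q$. In $\B(V)$, the element $(\ad x)^m(y)$ then vanishes exactly when $\prod_{j<m}(1-q^jq_{xy}q_{yx})=0$. Minimality gives $q^{m-1}q_{xy}q_{yx}=1$, and Lemma~\ref{lem:diag} gives a contradiction.

Now let $K$ be nonabelian, so that $\{U,U'\}$ is a pair from Theorem~\ref{thm:two}. If $E$ is an isolated vertex of $W$, then it is a line with $q_E=-1$ by Lemma~\ref{lem:mono}(2). Otherwise $W$ is one of the paths in Theorem~\ref{thm:three}, with $E$ at one end. Deleting $E$ must leave one of the pairs of dimensions in Theorem~\ref{thm:two}. In all cases,
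\begin{equation}\label{eq:alt}
\dim E=1\qquad\text{or}\qquad\dim U=\dim U'=\dim E=2.
\end{equation}

\emph{Case 1: $\dim U=1$.} The module $U^{\otimes m}\otimes U'$ is simple of dimension at least three. This contradicts \eqref{eq:alt}.

\emph{Case 2: $\dim U'=1$.} Here $q_E=\pm q_{U'}\ne-1$, so $E$ is not isolated. The path must have dimensions $(1,1,3)$. Thus the type is $\Gamma_3$, $E$ is a line, and $m\le3$. It follows that $\B(U)(m)$ has a nonzero component of central group degree. By \eqref{eq:parity}, $m=2$. But $u_x^2=0$, and for $x\ne y$ the product $u_xu_y$ has the noncentral degree $\epsilon^{\pm1}g^2$. This is a contradiction.

In the remaining cases both $U$ and $U'$ have dimension at least two. Then $q_E=(-1)^{m+1}$ and $m\le3$. Since $q_E\ne1$, we get
\[
m=2,\qquad q_E=-1.
\]

\emph{Case 3: $\dim U'\ge3$.} The type is $\Gamma_3$ or $\Gamma_4$, with $X=U'$. By \eqref{eq:parity}, the support of $E$ is not central. This contradicts \eqref{eq:alt}.

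\emph{Case 4: $\dim U=4$ and $\dim U'=2$.} The type is $\Gamma_4$, and $E$ is a line of some degree $\epsilon^jg^2h$. Conjugation by $g$ sends this element to $\epsilon^{-j-1}g^2h$. Since $\epsilon^{2j+1}\ne1$, the degree is not central, which is impossible for a line.

\emph{Case 5: $\dim U=3$ and $\dim U'=2$.} The type is $\Gamma_3$, so $p\ne3$ and $q_E^2-q_E+1=3\ne0$. By Theorem~\ref{thm:three}, the line $E$ is isolated.

The centre of $K$ acts by scalars on $U$ and $U'$, and its index $6$ is nonzero in $\kk$. So $\B(U)(2)$ and $\B(U)(2)\otimes U'$ are semisimple. Hence $E$ is a summand of $N\otimes U'$ for some simple $N\subseteq\B(U)(2)$. This forces $N\simeq E\otimes U'^*$. As the monodromy with $E$ is trivial, $q_N=q_Eq_{U'}=1$.

On the other hand, the formula in Theorem~\ref{thm:two}(2) gives $c^3=-\id$ on $U\otimes U$. Therefore $c^2-c+1$ vanishes on $\B(U)(2)=(U\otimes U)/\ker(1+c)$. Neither $1$ nor $-1$ is a root of this polynomial. The twist on $\B(U)(2)$ is $q_U^2c^2=c^2$, so it has no eigenvalue $1$. This contradicts $q_N=1$.

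\emph{Case 6: $\dim U=\dim U'=2$.} The type is $\Gamma_2$. Its description is symmetric, so we may take $(X,Y)=(U,U')$.

For $0\ne v\in U_g$, the basis $v,hv$ of $U$ has diagonal braiding with $q_{11}=q_{22}=-1$ and $q_{12}=q_{21}=-\rho(\epsilon)=\pm1$. Thus $c^2=\id$ on $U\otimes U$, and likewise on $U'\otimes U'$. The space $D=\B(U)(2)$ is the line spanned by $v\,(hv)$. It has degree $\epsilon g^2$, and $(hv)\,v=-\rho(\epsilon)\,v\,(hv)$. Hence
\[
h\cdot\bigl(v\,(hv)\bigr)=\rho(h^2)\,(hv)\,v=-\rho(\epsilon h^2)\,v\,(hv).
\]
The monodromy of $D$ with $U'$ is therefore $-\rho(\epsilon h^2)\sigma(\epsilon g^2)=-1$.

We have $E\simeq D\otimes U'$, so $E$ has monodromy $-\id$ with $U'$. Its support $\epsilon g^2\supp U'$ does not commute with $g$, so $E$ is adjacent to $U$ as well. The graph of $W$ is a triangle, contrary to Theorem~\ref{thm:three}.
\end{proof}

\section{Reflections and rigidity}\label{sec:refl}

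\subsection{Reflections of pre-Nichols algebras}

Let $V=V_1\oplus\dots\oplus V_\theta$ be a sum of simple modules over $K=\langle\supp V\rangle$, with $\dim\B(V)<\infty$. Put $a_{ii}=2$ and $a_{ij}=a_{V_iV_j}$ for $j\ne i$.

We use the following facts from \cite{AHS} and \cite[Chapters~13 and~14]{HSbook}. The reflection $r_iV$ is the sum of the simple modules $V_i^*$ and $(\ad V_i)^{-a_{ij}}(V_j)$ for $j\ne i$. Its Nichols algebra has dimension $\dim\B(V)$. It comes with the involution
\[
s_i(\alpha_j)=\alpha_j-a_{ij}\alpha_i
\]
of $\Z^\theta$. The Weyl groupoid is finite, so along some sequence of reflections the product of these involutions maps $\N^\theta$ onto $-\N^\theta$.

Reflections preserve connectedness of the graph \cite[Proposition~4.6]{CH}. The support of $r_iV$ generates $K$, since it generates a normal subgroup that contains $\supp V_i$ and meets each $\supp V_j$.

The next lemma is a form of the reflection of Nichols systems in \cite[Chapter~13]{HSbook}. We let $s_i$ act on Laurent polynomials by $t^\beta\mapsto t^{s_i\beta}$.

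\begin{lemma}\label{lem:reflect}
Let $R$ be a finite-dimensional $\N^\theta$-graded pre-Nichols algebra of $V$. Fix $i$, and suppose that
\begin{equation}\label{eq:cond}
\parbox{0.82\textwidth}{$R\to\B(V)$ is injective on $R_{V_i}$ and on $(\ad V_i)^m(V_j)$ for all $j\ne i$ and $m\ge0$.}
\end{equation}
Then there is an $\N^\theta$-graded pre-Nichols algebra $R'$ of $r_iV$ with
\[
\dim R'=\dim R,\qquad
\frac{h_{R'}}{h_{\B(r_iV)}}=s_i\Bigl(\frac{h_R}{h_{\B(V)}}\Bigr).
\]
\end{lemma}

\begin{proof}
The projections onto $\B(V_i)$ give decompositions $R=P\#\B(V_i)$ and $\B(V)=\overline P\#\B(V_i)$. Here $P\to\overline P$ is a surjection of Hopf algebras in the category of Yetter--Drinfeld modules over $\B(V_i)\#\kk K$. Grade them by the total degree in the $V_j$ with $j\ne i$. Then $P$ is generated by
\[
P(1)=\bigoplus_{j\ne i}\ad\B(V_i)(V_j),
\]
and $P(1)\to\overline P(1)$ is bijective by \eqref{eq:cond}.

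By \cite[Sections~7 and~8]{HSdual}, there is a braided monoidal equivalence $\Omega$ from this category to the one over $\B(V_i^*)\#\kk K$. It preserves underlying modules over $K$, and
\[
\Omega(\overline P)\#\B(V_i^*)\simeq\B(r_iV).
\]
It is compatible with $\Z^\theta$-gradings when $V_i^*$ has degree $-\alpha_i$. Applying $s_i$ to the degrees gives the standard grading of $\B(r_iV)$.

Put $R'=\Omega(P)\#\B(V_i^*)$, regraded by $s_i$. Since $\Omega$ is monoidal, $R'$ is generated by $V_i^*$ and $\Omega(P(1))$. The map $R'\to\B(r_iV)$ is bijective on the parts of degree at most one in the indices $j\ne i$. Hence $R'$ is generated by $r_iV$, placed in degrees $\alpha_1,\dots,\alpha_\theta$. So it is a pre-Nichols algebra of $r_iV$, and it has dimension $\dim R$. Both sides of the asserted identity equal $s_i(h_P/h_{\overline P})$.
\end{proof}

\subsection{Connected graphs}

\begin{theorem}\label{thm:connected}
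Let $V$ be semisimple over $K=\langle\supp V\rangle$, with a connected graph on $\theta\ge2$ vertices. Then every finite-dimensional pre-Nichols algebra $R$ of $V$ with $(\dim R)1_\kk\ne0$ equals $\B(V)$.
\end{theorem}

\begin{proof}
We use induction on $\dim R$, for all groups and modules at once. By Lemma~\ref{lem:div}(2), we may assume that $R$ is $\N^\theta$-graded.

We begin with an observation. Let $V'\subsetneq V$ be a sum of vertices. It is semisimple over the normal subgroup $\langle\supp V'\rangle$, and $\dim R_{V'}$ is a proper divisor of $\dim R$. By Lemma~\ref{lem:mono}(1) and induction, each component of the graph of $V'$ with at least two vertices generates a Nichols algebra. By Proposition~\ref{prop:comp}, $R_{V'}$ is a Nichols algebra provided that each isolated vertex of $V'$ generates one.

\emph{Step 1: $R_{V_i}=\B(V_i)$ for every $i$.} If $V_i$ is simple over $\langle\supp V_i\rangle$, this is Lemma~\ref{lem:neighbour}. Otherwise $\dim V_i>1$, so $K$ is nonabelian. Theorems~\ref{thm:two} and~\ref{thm:three} give $\dim V_i\le4$. By Clifford's theorem, the simple summands of $V_i$ over $\langle\supp V_i\rangle$ have dimension at most two.

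An isolated summand is simple over the group generated by its own support. That group is abelian, so the summand is a line. It generates a Nichols algebra by Proposition~\ref{prop:simple}, and the observation applies.

\emph{Step 2: condition \eqref{eq:cond} holds for every $i$.} For $\theta=2$, this follows from Step~1 and Proposition~\ref{prop:serre}. For $\theta\ge3$, take $V'=V_i\oplus V_j$, and decompose $V_i$ and $V_j$ separately over $\langle\supp V'\rangle$. Each summand generates a Nichols algebra inside $\B(V_i)$ or $\B(V_j)$. The observation gives $R_{V'}=\B(V')$, which implies \eqref{eq:cond}.

\emph{Step 3.} Lemma~\ref{lem:reflect} now applies for every $i$. The reflected algebra has the same dimension, and its graph is again connected. Steps~1 and~2 therefore apply to it, and we may reflect along any sequence of indices.

By Lemma~\ref{lem:div}(3), each of the resulting quotients of Hilbert series is a polynomial. So if $t^\beta$ occurs in $h_R/h_{\B(V)}$, then the image of $\beta$ lies in $\N^\theta$ after any sequence of reflections. Some sequence maps $\N^\theta$ to $-\N^\theta$, so $\beta=0$. Hence $h_R=h_{\B(V)}$.
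\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We work over $K=\langle\supp V\rangle$. Suppose first that $V$ is semisimple and $R\ne\B(V)$. Let $Z$ be the first kernel, of degree $n$. By Proposition~\ref{prop:comp}, Lemma~\ref{lem:mono}(1) and Theorem~\ref{thm:connected}, $Z$ is a sum of first kernels of algebras $R_U$ with $U$ isolated.

Fix such a vertex $U$ and put $L=\langle\supp U\rangle$. Then $U$ is simple over $L$, and the supports of the other vertices act on it by scalars. So Proposition~\ref{prop:simple} describes every composition factor $E$ of the first kernel of $R_U$, over $L$ or over $K$. We have $\dim U>1$, and $E$ is a line with some degree $g\in Z(L)$ and character $\chi$, where
\[
\chi(g)=q_U^n=-1\ne1.
\]

Since $\chi$ is trivial on $[L,L]$, condition (E1) holds. The conjugacy class $\supp U$ maps to a single generator of the cyclic group $L/Z(L)[L,L]$, and $g$ is a product of $n$ elements of this class. Therefore $\mu$ divides $n$, and (E2) holds. Thus $U$ is exceptional. This proves the second assertion for semisimple $V$.

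For the first assertion we use induction on $\dim R-\dim V$. The line $E$ has trivial monodromy with $U$. As a subquotient of $U^{\otimes n}$, it also has trivial monodromy with the other vertices of $V$. It then has trivial monodromy with all composition factors of $Z$. By \cite[Theorem~2.2]{Gr},
\[
\dim\B(V\oplus Z^\sss)=2^{\dim Z}\dim\B(V).
\]
Lemma~\ref{lem:div}(2), applied to $V\oplus Z$, gives a pre-Nichols algebra of $V\oplus Z^\sss$ of dimension $\dim R$. By induction, $\dim R/\dim\B(V\oplus Z^\sss)$ is a power of two. Hence so is $\dim R/\dim\B(V)$.

Finally, let $V$ be arbitrary. Applying Lemma~\ref{lem:div}(2) to $R$ and to $\B(V)$ gives pre-Nichols algebras of $V^\sss$ of dimensions $\dim R$ and $\dim\B(V)$. By Lemma~\ref{lem:div}(3),
\[
\dim\B(V^\sss)\ \big|\ \dim\B(V)\ \big|\ \dim R.
\]
Both assertions now follow from the semisimple case.
\end{proof}

\section{Generation of pointed Hopf algebras}\label{sec:pointed}

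\begin{proof}[Proof of Theorem~\ref{thm:pointed}]
Let $Q$ be the diagram of $H$. Then $Q^*$ is a pre-Nichols algebra of $V^*$ of dimension $\dim H/|G|$; see \cite[Lemma~6.1]{X1}. Also $\dim\B(V^*)=\dim\B(V)$. By Theorem~\ref{thm:main},
\[
\dim H=2^s|G|\dim\B(V)
\]
for some $s\ge0$. There are inclusions of Hopf algebras $\B(V)\#\kk G\subseteq\gr H'\subseteq\gr H$. The Nichols--Zoeller theorem shows that $\dim H/\dim H'$ divides $2^s$.

Duality preserves the graph, the scalars $q_U$ and the groups $\langle\supp U\rangle$. If $V$ has no exceptional factor, then neither has $V^*$, and $s=0$. The inclusions above are then equalities.

It remains to consider the three cases. Case (3) is immediate from the definition. For the others, suppose $U$ is exceptional and put $L=\langle\supp U\rangle$. Then
\[
L\trianglelefteq\langle\supp V\rangle\trianglelefteq G.
\]
By Lemma~\ref{lem:mono}(1), $U$ is simple over $L$. So $L$ is nonabelian and is generated by one of its conjugacy classes. In particular, $L/[L,L]$ is cyclic.

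By (E1), the Sylow $2$-subgroup of $Z(L)$ is nontrivial. It is subnormal in $G$, so $O_2(G)\ne1$. This settles (1). For (2):
\begin{itemize}
\item A nilpotent group with cyclic abelianization is cyclic, so $G$ is not nilpotent.
\item If $G$ is quasisimple, then $L=G$ is perfect, contrary to (E1).
\item A nonabelian dihedral group with cyclic abelianization has trivial centre, so $G$ is not dihedral.
\item A nonabelian subnormal subgroup of $S_n$ is $A_n$ or $S_n$ and has trivial centre, so $G$ is not symmetric.\qedhere
\end{itemize}
\end{proof}

We finish with the precise form of the problem that remains.

\begin{proposition}\label{prop:remaining}
Suppose that some finite-dimensional pre-Nichols algebra over a finite group, of dimension nonzero in $\kk$, is not a Nichols algebra. Then there are an exceptional simple module $U$, a pre-Nichols algebra $R$ of $U$, and a homogeneous primitive element $e\in R$ such that
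\[
R/(e)=\B(U),\qquad\dim R=2\dim\B(U).
\]
The line $\kk e$ has self-braiding $-1$ and trivial monodromy with $U$, and $e$ is central in the braided sense.
\end{proposition}

\begin{proof}
The proof of Theorem~\ref{thm:main} gives a counterexample generated by an exceptional module $U$ that is simple over $\langle\supp U\rangle$. Choose a counterexample $R$ for this $U$ of least dimension. By Lemma~\ref{lem:div}(3), its proper pre-Nichols quotients all equal $\B(U)$.

Let $\kk e$ be a simple submodule of the first kernel, of degree $n$. It is described by Proposition~\ref{prop:simple}. The element $e^2$ and the braided commutators of $e$ with $U$ are primitive of degree greater than $n$. They generate a Hopf ideal that does not contain $e$, so they vanish by minimality. Minimality also gives $R/(e)=\B(U)$.

The ideal $(e)=Re$ is a cyclic module over $R/(e)$, so $\dim R\le2\dim\B(U)$. Equality holds because $\dim R$ is a proper multiple of $\dim\B(U)$.
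\end{proof}

Thus a positive answer to the question of \cite{X1} for all finite groups is equivalent to the nonexistence of these extensions with $U$ admissible.

\end{document}
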